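\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\tr}{\mathsf{T}}

\begin{document}
\title{Algebraic interval exchanges of bounded type\\ without substitution rules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct interval exchange transformations that have algebraic lengths and are linearly recurrent, but are not substitutive. Thus the conjecture that an algebraic irrational with bounded partial quotients is quadratic does not extend to interval exchanges. We also prove that, for a fixed permutation and a fixed number field, it is undecidable whether a linearly recurrent interval exchange is substitutive. Both results come from a theorem that realizes prescribed systems of matrices as exact renormalization dynamics of interval exchanges.
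\end{abstract}
\tableofcontents

\section{Introduction}

Lagrange's theorem on periodic continued fractions can be read as a statement about tilings: a Sturmian tiling has a substitution structure exactly when its slope is quadratic. Harriss and Lamb \cite{HL} determined which projection tilings of the line with an interval window admit substitution rules, allowing the tiles to be labelled in any way. They also expressed their answer in terms of exchanges of two and three intervals. See \cite{Ad,BMP} for related criteria. Harriss, Koivusalo and Walton \cite{HKW} have since characterized the substitutional Euclidean cut and project sets in every dimension.

For interval exchange transformations (IETs) on more intervals, Boshernitzan and Carroll \cite{BC} proved Lagrange's theorem when the lengths lie in a quadratic field; see also \cite{DP}. Self-similar IETs also occur over fields of higher degree, where they are subject to arithmetic restrictions \cite{PLV}.

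A substitutive IET has two basic properties. Its lengths are algebraic up to scale, and it is linearly recurrent. The second property is the analogue of having bounded partial quotients; see \cite{KM} for IETs of bounded type. This suggests two questions.
\begin{itemize}
\item Is every linearly recurrent IET with algebraic lengths substitutive?
\item Is there any effective criterion that tells which of these IETs are substitutive?
\end{itemize}
For two intervals, the first question is the classical open problem of whether an algebraic number of degree at least three can have bounded partial quotients. The expectation there is that it cannot. We show that for general IETs both questions have a negative answer.

\section{Main results}\label{sec:main}

We code the orbits of an IET $f=(\pi,\mu)$, with permutation $\pi$ and length vector $\mu$, by the exchanged intervals that they visit. We call $f$ \emph{linearly recurrent} if there is a constant $C$ such that, for all $n$, every word of length $n$ in the coding occurs in every word of length $Cn$. We call $f$ \emph{substitutive} if its subshift is the image of a primitive substitution subshift under a letter-to-letter map. This is the symbolic form of the notion in \cite{HL}, in which labels may be added to the tiles. All IETs constructed below are minimal.

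\begin{theorem}\label{thm:exist}
Let $\ell\equiv3\pmod4$ be a sufficiently large prime and let $K=\Q(\cos(\pi/\ell))$. There is a linearly recurrent IET with lengths in $K$ that is not substitutive.
\end{theorem}

Such IETs cannot be told apart from the substitutive ones by any algorithm.

\begin{theorem}\label{thm:undec}
Let $K$ be as above and let $\mathcal A\subset\N$ be recursively enumerable. There are a permutation $\pi$ and a computable sequence of length vectors $\mu(a)$, $a\in\N$, with entries in $K$, such that
\begin{itemize}
\item[(i)] every $(\pi,\mu(a))$ is linearly recurrent;
\item[(ii)] $(\pi,\mu(a))$ is substitutive if and only if $a\in\mathcal A$.
\end{itemize}
In particular, substitutivity is undecidable for linearly recurrent IETs with one fixed permutation over one fixed field.
\end{theorem}

\begin{example}\label{ex}
The simplest of our IETs is renormalized by two fixed nonnegative integer matrices $V$ and $W$, which occur in the order
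\[
V\,V\;(WV)(WV)\;(W^2V)(W^2V)\;(W^3V)(W^3V)\cdots.
\]
This expansion is bounded and is not eventually periodic, yet it converges to an algebraic direction.
\end{example}

There is also a geometric version.

\begin{theorem}\label{thm:surface}
Let $K$ be as above. There is a translation surface, glued from rectangles with sides in $K$ and marked at their corners, with the following properties. The forward Teichm\"uller geodesic for the direction of slope one stays in a compact subset of the stratum. The measured foliation in this direction is not an invariant foliation of any pseudo-Anosov map of the marked surface.
\end{theorem}

The proofs have two parts. First, a family of $3\times3$ matrices has algebraic vectors whose expansions list the successive counter values of a counter machine (Section~\ref{sec:subst}). Second, these matrices, like all suitable perturbations of affine iterated function systems, can be realized by Dehn twists acting on a subspace of length vectors. This is Theorem~\ref{thm:real}, and it takes most of the work.

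We use the twist constructions of Thurston \cite{Th} and Penner \cite{Pe}. The resulting induction is close to those of \cite{FZ,DU}. Symmetric integer matrices were used to obtain algebraic intersection data by Pankau \cite{Pa}. The quadratic form that increases under Penner's twists was exploited by Shin and Strenner \cite{SS}. Simulation of machines by piecewise linear maps is classical \cite{KCG}. The nearest analogue of Theorem~\ref{thm:exist} that we know concerns Hurwitz complex continued fractions, where certain algebraic points on circles have bounded nonperiodic expansions \cite{He,BG}. The mechanism here is different.

Both the degree of $K$ and the number of intervals are very large. Our results say nothing about the classical problem for two intervals.

\section{Preliminaries}

\subsection{Interval exchanges from twists}\label{sec:penner}

A \emph{Penner system} is a matrix $\Omega=(\Omega_{ij})_{i\in I,j\in J}$ of positive integers. We call the elements of $I$ \emph{rows}, those of $J$ \emph{columns}, and both \emph{bands}. We extend $\Omega$ to a symmetric matrix on $I\sqcup J$ with zero diagonal blocks. The \emph{twist} at a band $v$ is the linear map that replaces $x_v$ by $x_v+(\Omega x)_v$ and fixes the other coordinates. A \emph{full word} is a product of twists in which every band occurs. A product of two full words is a positive matrix.

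Take $\Omega_{ij}$ \emph{cells} in row $i$ and column $j$. Choose a cyclic order $a\mapsto a^{\to}$ on the cells of each row, and a cyclic order $a\mapsto a^{\uparrow}$ on those of each column. Given a positive vector $x$, attach the interval $[-x_i,x_j)$ to each cell $a$ in row $i$ and column $j$, and put
\[
f_x(a,\xi)=\begin{cases}
(a^{\uparrow},\xi+x_i)&\text{if }\xi\in U_a=[-x_i,x_j-x_i),\\
(a^{\to},\xi-x_j)&\text{if }\xi\in R_a=[x_j-x_i,x_j).
\end{cases}
\]
Placing the intervals end to end makes $f_x$ an IET. Its permutation does not depend on $x$, and its lengths are coordinates of $x$.

\begin{lemma}\label{lem:induce}
Let $x$ be the image of a positive vector $x'$ under a twist. Then $f_{x'}$ is the first return map of $f_x$ to the domain of $f_{x'}$, and the towers over its exchanged intervals partition the domain of $f_x$. Membership of each of these intervals is determined by a bounded number of letters of the forward $f_x$-coding.
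\end{lemma}

\begin{proof}
By symmetry, suppose that the twist is at a row $i$ with $m$ cells. A point $(a,\xi)$ of this row makes its next $m$ moves to the right exactly when $\xi-(\Omega x)_i\ge-x_i$, that is, when $\xi\geq-x_i'$. This recognizes the smaller domain. Every other point of the row moves up within $m$ steps, and so enters that domain.

If $-x_i'\le\xi<x_j-x_i'$, the point moves right $m$ times outside the smaller domain, and then moves up to $(a^\uparrow,\xi+x_i')$. All other points of the smaller domain return in one step, in agreement with $f_{x'}$.
\end{proof}

Thus a row twist prefixes each letter $U_a$ of that row by all the letters $R$ of the row. A column twist does the same with $U$ and $R$ interchanged. Every row meets every column, so the substitution given by three consecutive full words has a positive incidence matrix.

\begin{lemma}\label{lem:iet}
Let $W_1,W_2,\ldots$ belong to a finite set of full words. Let $x^{(k)}$ be positive vectors with $x^{(k-1)}=W_kx^{(k)}$, and put $f=f_{x^{(0)}}$.
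\begin{itemize}
\item[(i)] $f$ is minimal and linearly recurrent.
\item[(ii)] If $(W_k)$ is eventually periodic, then $f$ is substitutive.
\item[(iii)] If $f$ is substitutive, then the $x^{(k)}$ lie on finitely many rays.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta_k$ be the sum of the coordinates of $x^{(k)}$. Positivity of $W_{k+1}W_{k+2}$ gives $x_v^{(k)}\asymp\delta_k\asymp\delta_{k+1}$ and $\delta_{k+2}\le\delta_k/2$. The towers over the intervals exchanged by $f_k=f_{x^{(k)}}$ have comparable heights, by the positivity noted above. They fill the domain, so their heights are $\asymp1/\delta_k$.

(i) Fix a row $i$ and a column $j$, and undo the twists of $W_{k+1}$ one at a time. Suppose that the first twist at $i$ or $j$ is at $i$. Then $x_i^{(k)}\ge x_j^{(k)}+x_i^{(k+1)}$. The other case is symmetric, so $|x_i^{(k)}-x_j^{(k)}|\asymp\delta_k$. The nonempty two-letter cylinders of $f_k$ are intervals of length $x_i^{(k)}$, $x_j^{(k)}$ or $|x_i^{(k)}-x_j^{(k)}|$. Hence they all have length $\asymp\delta_k$.

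An interval of length $\asymp\delta_k$ contains a floor of a tower of level $k+m$, with $m$ bounded. Every tower of level $k+m+3$ passes through this floor. So every orbit visits the interval within $O(1/\delta_k)$ steps, and in particular $f$ is minimal. Given a word of length $n$, take the first level $k$ at which all heights are at least $n$. The word occurs within two consecutive towers of that level, so its cylinder contains an interval of length $\asymp\delta_k$. Since $1/\delta_k=O(n)$, linear recurrence follows.

(ii) The subshift is generated by a nonerasing morphic image of a primitive substitution subshift. Such a subshift is substitutive \cite{Du}.

(iii) Let the subshift be a letter-to-letter image of that of a primitive substitution $\zeta$, with Perron eigenvalue $\theta$ and invariant probability measure $\nu$. The subshift is then uniquely ergodic, so the frequency of a word is the normalized length of its cylinder. By Lemma~\ref{lem:induce} and induction, each interval exchanged by $f_k$ is a union of cylinders of a common length $O(\sum_{i\le k}1/\delta_i)=O(1/\delta_k)$.

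Choose $m$ with $\theta^m\asymp1/\delta_k$ such that all the words $\zeta^m(\alpha)$ exceed this length. Counting occurrences that start in $\zeta^m(\alpha)$ inside $\zeta^m(\alpha\beta)$, we find that the normalized length of the interval is
\[
\theta^{-m}\sum_{\alpha\beta}n_{\alpha\beta}\,\nu[\alpha\beta],\qquad n_{\alpha\beta}\in\{0,1,2,\ldots\}.
\]
The sum is over the two-letter words of $\zeta$. The length is $O(\delta_k)$, so the integers $n_{\alpha\beta}$ are bounded. Hence $\theta^mx^{(k)}$ ranges over a finite set.
\end{proof}

\subsection{Arithmetic}\label{sec:arith}

Let $\ell=2d+1$ be prime. The field $K=\Q(\cos(\pi/\ell))$ is totally real of degree $d$, with ring of integers $\OO=\mathbb Z[2\cos(\pi/\ell)]$. We write $\sigma$ for its real embeddings.

Let $E$ be the adjacency matrix of a path on $d$ vertices with a loop at one end. Its eigenvalues are the conjugates of $2\cos(\pi/\ell)$, and that number has a positive eigenvector $\mathbf w\in K^d$. Substituting $E$ for $2\cos(\pi/\ell)$ turns $\alpha\in\OO$ into a symmetric integer matrix $\alpha(E)$ with $\alpha(E)\mathbf w=\alpha\mathbf w$. By the spectral theorem there is a constant $C_K$ such that
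\begin{equation}\label{eq:dom}
\alpha>C_K\max_{\sigma\ne\mathrm{id}}|\sigma(\alpha)|\quad\Longrightarrow\quad\text{all entries of $\alpha(E)$ are positive.}
\end{equation}

\begin{lemma}\label{lem:squares}
There is a positive integer $Z_0=Z_0(K,n)$ such that every totally positive definite symmetric $n\times n$ matrix over $Z_0\OO$ is a sum of $2n+3$ squares of linear forms over $\OO$.
\end{lemma}

\begin{proof}
Hsia, Kitaoka and Kneser \cite{HKK} proved the following. A totally positive definite $\OO$-lattice of rank at least $2n+3$ represents every totally positive definite lattice of rank $n$ that it represents at all finite places, provided that the latter has sufficiently large minimum. Here the minimum is the least trace of a nonzero value.

At each finite place, the sum of $2n+3$ squares has Witt index at least $n$. Away from $2$ it contains $n$ unimodular hyperbolic planes, and above $2$ it contains $n$ hyperbolic planes scaled by a fixed power of $2$. So the local conditions hold when $Z_0$ is a large power of $2$. The minimum is at least $Z_0$.
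\end{proof}

\section{The realization theorem}

\subsection{Statement}

For $s\in\R^n$ put $\phi(s)=s_1$ and $\rho(s)=(s_2,\ldots,s_n)$. Let $\oo=(1,0,\ldots,0)$. Fix the following data:
\begin{itemize}
\item a field $K$ as in Section~\ref{sec:arith}, and a bounded set $\mathcal B\subset\{\phi\ge1\}$;
\item a finite directed graph $\GG$ in which every vertex has an incoming edge;
\item a vector $y_e$ with $\phi(y_e)=1$ for each edge $e$, such that the vectors of the edges entering any one vertex are linearly independent.
\end{itemize}
In this section $T$ is an integer tending to infinity. Implied constants may depend on anything that is fixed, but not on $T$.

\begin{theorem}\label{thm:real}
There is an absolute positive integer $H$ with the following property. Suppose that for each large $T$ we are given a positive unit $\lambda\asymp T^{12H}$ of $\OO$ and matrices $g_e\in GL_n(\OO)$ such that:
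\begin{itemize}
\item[(a)] $g_e=\hat g_e+O(\lambda^{-10})$, where
\[
\hat g_es=\lambda\phi(s)y_e+(0,h_e\rho(s)),\qquad h_e=O(T^{-1}),\quad h_e^{-1}=O(T^3);
\]
\item[(b)] for each $\sigma\ne\mathrm{id}$, the quantities $\sigma(\lambda)^{\pm1}$ and $\sigma(g_e)^{\pm1}$ are $O(T)$, and either $\|\sigma(g_e)\|\le\frac12$ for all $e$, or $\|\sigma(g_e)^{-1}\|\le\frac12$ for all $e$.
\end{itemize}
Then for large $T$ there are a Penner system, full words $W_e$, and injective linear maps $X_p:\R^n\to\R^{I\sqcup J}$ defined over $K$, such that for every edge $e:p\to p'$
\[
W_eX_p=X_{p'}g_e,\qquad\text{and}\qquad X_{p'}g_es>0\ \text{ for all }s\in\mathcal B.
\]
\end{theorem}

We first construct $\Omega$ with entries in $\OO$, and pass to integers at the end. Our plan is to prescribe the history of every band, and then to find $\Omega$ by interpolation, as a small perturbation of a matrix with constant entries. The symmetry of $\Omega$ imposes an exact quadratic identity on these histories. We establish it first up to a positive definite remainder, and then remove the remainder using Lemma~\ref{lem:squares}.

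A quantity is \emph{moderate} if it is $O(T^C)$ for an absolute exponent $C$, independent in particular of $H$. An element of $\OO$ is \emph{tame} if its images under all $\sigma\ne\mathrm{id}$ are moderate. Only finitely many such exponents occur in the proof, and $H$ is taken much larger than all of them.

\subsection{Times and profiles}

Replace each vertex $p$ of $\GG$ by two \emph{times} joined by an arrow $p_0\to p_1$. Replace each edge $e:p\to p'$ by a chain of times
\[
p_1=e_1\to e_2\to\cdots\to e_{12}=p'_0,
\]
and put $e_0=p_0$ and $e_{13}=p'_1$. The \emph{position} of $e_k$ is $k$ modulo $12$, so each time is even or odd. Let $\NN(\tau)$ be the set of neighbours of the time $\tau$. The graph of times has no cycle of length four.

Each time carries a copy of $\R^n$. We identify the copies at neighbouring times by $g_e$ along $e_{11}\to e_{12}$, and by the identity along all other arrows. When working along an edge we use the coordinates of its source. \emph{Until Section~\ref{sec:round} we use $\hat g_e$ in place of $g_e$.}

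For $1\le k\le12$, the \emph{step} $(e,k)$ has \emph{centre} $e_k$ and \emph{ends} $e_{k\pm1}$. Distinct steps with the same centre occur only at the times $p_0$ and $p_1$, and they share an end.

Rows will be called even bands and columns odd bands. A \emph{profile} of a band $v$ consists of:
\begin{itemize}
\item a covector $z_v(t)$, its \emph{height}, at each time $t$ of its own parity;
\item a covector $w_v(\tau)$, its \emph{circumference}, at each time $\tau$ of the other parity;
\item an integer \emph{multiplicity} $P_v(e,k)\ge0$ for each step whose ends have its parity.
\end{itemize}
These must satisfy
\begin{equation}\label{eq:profile}
z_v(e_{k+1})-z_v(e_{k-1})=P_v(e,k)\,w_v(e_k).
\end{equation}
Summing along $e$ gives the \emph{closing equation} of $e$. For given multiplicities, a profile is determined by its circumferences and its heights at the times $p_0$ or $p_1$. These are arbitrary subject to the closing equations. Our aim is to achieve
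\begin{equation}\label{eq:aim}
w_v(\tau)=\sum_{v'}\Omega_{vv'}z_{v'}(\tau)\qquad\text{for all $v$ and $\tau$}.
\end{equation}
Then \eqref{eq:profile} describes $P_v(e,k)$ twists at $v$.

Let $\Pi$ be a fixed integer greater than four times the number of bands listed in Section~\ref{sec:bands}. Put $\Pi_k=\Pi T^6$ if $k\equiv2,\ldots,9\pmod{12}$, and $\Pi_k=\Pi$ otherwise. There are $D>0$ and positive numbers $c_k$ with
\begin{equation}\label{eq:c}
c_{k+1}=c_{k-1}+D\Pi_kc_k,\qquad c_{k+12}=\lambda c_k,\qquad c_0=1.
\end{equation}
Indeed, choose $D$ so that the product of the twelve transfer matrices of this recurrence has Perron eigenvalue $\lambda$. Then
\[
D\asymp T^{H-4},\qquad c_{k+1}\asymp D\Pi_kc_k,\qquad c_{-1}\asymp D^{-1}.
\]
In particular, every moderate quantity is $O(DT^{-3})$. The formula $c(e_k)=c_k\phi$ defines a covector $c(t)$ at every time, since $\phi\circ\hat g_e=\lambda\phi$. All circumferences will be close to it.

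Put $a_k=T^{-10k}c_{k-1}$, and define a norm at each time by
\begin{gather*}
|s|_{p_0}=c_{-1}|s|,\qquad |s|_{p_1}=T^{-3}|s|,\\
|s|_{e_k}=a_k|\phi(s)|+T^{-3}|\rho(s)|\quad(2\le k\le10),\qquad
|s|_{e_{11}}=a_{11}|\phi(s)|+T^{-3}|h_e\rho(s)|.
\end{gather*}
We write $\|\cdot\|_t$ for the dual norm, and $\|\cdot\|_{t,\tau}$ for the norm of a bilinear form. Note that
\[
D|s|_{e_{12}}\asymp|\hat g_es|\asymp\lambda|\phi(s)|+|h_e\rho(s)|.
\]
Since $a_2\asymp DT^{-20}$ and $a_{k+1}/a_k=O(DT^{-4})$, the definitions give:
\begin{itemize}
\item[(N1)] For neighbours $t,\tau$ we have $\|f\|_\tau=O(DT^{-3})\|f\|_t$, unless $(\tau,t)=(e_{11},e_{12})$. In that case $\|f\|_\tau=O(\|f\|_t)$ provided that $f(\oo)=0$.
\item[(N2)] For $0\le i\le k\le11$, the ratio $\|f\|_{e_k}/\|f\|_{e_i}$ is moderate.
\end{itemize}

\subsection{The bands}\label{sec:bands}

For each time $\tau$, partition the times of the opposite parity into \emph{blocks}: the set $\NN(\tau)$, and singletons. Covectors on $\NN(\tau)$ are identified through $\tau$. For a block $S$ put $\|f\|_S=\max_{t\in S}\|f\|_t$, and choose a basis of covectors with
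\begin{equation}\label{eq:basis}
\Big\|\sum x_if_i\Big\|_S\asymp\max|x_i|.
\end{equation}
An Auerbach basis will do, but for blocks containing a time $p_0$ we make a specific choice.

Complete the vectors $y_e$ of the edges entering $p$ to a basis, using vectors of $\ker\phi$. Let $\psi_e$ be the member of the dual basis corresponding to $y_e$. For $S=\{p_0\}$ or $S=\NN(p_1)$, take $c_{-1}$ times the dual basis. For $S=\NN(e_{11})$ do the same, but replace $c_{-1}\psi_e$ by $a_{10}\lambda^{-1}\psi_e$. These choices satisfy \eqref{eq:basis}.

Let $Z=4Z_0$. Apart from one \emph{ballast} band of each parity, the bands come in pairs $v^+,v^-$:
\begin{itemize}
\item for each $\tau$ and each of its blocks $S$, there are $n$ \emph{main pairs}, one for each basis covector $f$, and $nZ$ \emph{unit pairs}, all with the parity of $S$;
\item for each edge $e$ there are $2n+3$ odd \emph{spare pairs}, for which we put $S=\{e_5\}$;
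\item for each edge $e$ there is one odd \emph{balancing pair}.
\end{itemize}
The number of bands does not depend on $T$.

\paragraph{Multiplicities.}
A \emph{boundary step} of $S$ is a step with exactly one end in $S$. Give a main, unit or spare pair multiplicity $\bar P=1$ at its boundary steps. Give the balancing pair of $e$ multiplicity $\bar P=1$ at $(e,12)$.

There is one exception. Suppose that $(e,11)$ is a boundary step of a main pair and that $e_{12}\in S$. By our choice of bases, $f(\oo)$ is $0$ or $c_{11}$ in the coordinates of $e$. In the second case we call the step \emph{exceptional} and put $\bar P=2$.

Each pair also has a \emph{reset position} in $\{2,\ldots,9\}$, where $\bar P=T^6$ in every edge. We choose it to avoid the positions of the boundary steps and of $\tau$. At most three of the four available positions are excluded. All remaining multiplicities are zero. In particular, a pair belonging to $(\tau,S)$ has multiplicity zero at every step centred at $\tau$.

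\paragraph{Mean profiles.}
For a pair of parity $\iota\in\{0,1\}$ put
\[
\bar z(p_\iota)=\lambda^{-1}\sum_{e\text{ entering }p}\Big(\sum_k\bar P(e,k)c_k\Big)\psi_e.
\]
Thus $\bar z(p_0)=O(c_{-1})$ and $\bar z(p_1)=O(1)$. Put $\bar w(\tau)=c(\tau)$, except at the reset position, where $\bar w$ is determined by the closing equation. There
\[
T^6(\bar w-c)=\bar z(p'_\iota)\circ\hat g_e-\sum_k\bar P(e,k)c_k\phi-\bar z(p_\iota)=O(1),
\]
because the first two terms cancel on $\oo$.

Along $e$ we have $\bar z(e_k)(\oo)=O(T^6c_{k-1})$. On $\ker\phi$ the heights are $O(|\rho|)$ before the reset and $O(|h_e\rho|)$ after it. Hence all $\|\bar z(t)\|_t$ and $\|\bar w(\tau)-c(\tau)\|_\tau$ are moderate.

\paragraph{Deviations.}
Except at exceptional steps, $v^\pm$ has multiplicities $\bar P$ and profile $(\bar z\pm\xi,\bar w\pm\omega)$. The \emph{deviation} $(\xi,\omega)$ is a solution of \eqref{eq:profile}, chosen as follows.

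The \emph{bump} of a covector $f$ on $S$ has $\xi=f$ on $S$ and $\xi=0$ elsewhere. It has $\omega=f$ or $-f$ at the centre of a boundary step, according as the step enters or leaves $S$, and $\omega=0$ elsewhere. This is consistent, since steps with a common centre share an end and there are no cycles of length four.

A main pair carries the bump of its basis covector. At an exceptional step we instead give $v^\pm$ multiplicity $2\pm1$ and circumference
\[
\frac{2\bar w\pm f}{2\pm1}=c(e_{11})\pm\frac{f-c(e_{11})}{2\pm1}.
\]
The heights are still $\bar z\pm\xi$. The last fraction vanishes on $\oo$, and so has norm $O(1)$ at $e_{11}$.

A spare pair carries the bump of a covector of size $O(1)$, to be chosen later. Unit pairs have no deviation for now.

The balancing pair of $e:p\to p'$ depends on a covector $u_e=O(T^{-2})$ at $p'_0$, also chosen later. Put
\[
\omega(p'_0)=u_e,\qquad \xi(p'_1)=u_e(y_e)\psi_e.
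\]
Let $\xi$ vanish at the other vertices of $\GG$. Let $\omega$ vanish at all other times except those in the reset position, where the closing equations determine it. In any edge entering $p'$, the height $\xi$ after the reset vanishes on $\oo$ and is $O(T^{-2})$ in the coordinates of $p'$. Hence $\omega=O(T^{-8})$ at the resets, and $\|\xi(t)\|_t=O(T)$ for all $t$.

\paragraph{Ballast.}
Write $\beta_v(\tau)=w_v(\tau)-c(\tau)$. Define the two ballast profiles by requiring
\begin{equation}\label{eq:totals}
\sum_vz_v(t)=c(t)/D,\qquad\sum_vP_v(e,k)=\Pi_k,\qquad\sum_vP_v(e,k)\beta_v(e_k)=0.
\end{equation}
A pair contributes to the last sum only at its reset, and there it contributes $O(1)$. So in positions $2,\ldots,9$ the ballast has $P\asymp T^6$ and $\beta=O(T^{-6})$. In the other positions it has $1\le P\le\Pi$ and $\beta=0$. It satisfies \eqref{eq:profile} by \eqref{eq:c}, and its heights have moderate norm.

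\begin{lemma}\label{lem:errors}
For all times $t,\tau$ of opposite parity,
\[
\|\beta_v(\tau)\|_\tau=O(D/T),\qquad\Big\|\sum_vz_v(t)\otimes\beta_v(\tau)\Big\|_{t,\tau}=O(D/T).
\]
\end{lemma}

\begin{proof}
The ballast and the exceptional steps give moderate contributions. Otherwise a pair contributes $2\bar z\otimes(\bar w-c)+2\xi\otimes\omega$ to the sum, and the first term is moderate. For a main pair, $\|\xi\|_t=O(1)$ and $\|\omega\|_\tau=O(DT^{-3})$ by (N1). For a balancing pair, $\|\xi\|_t=O(T)$ and $\|\omega\|_\tau=O(DT^{-2})$. For a spare pair both norms are moderate. Both estimates follow.
\end{proof}

\subsection{Energy}

We write $f^2=f\otimes f$. The \emph{energy} of a step is
\[
\mathcal E(e,k)=\sum_vP_v(e,k)\,w_v(e_k)^2.
\]
If \eqref{eq:aim} holds, this is the increment of the form $\sum_{i,j}\Omega_{ij}z_i\otimes z_j$ over the step. So we must arrange that the energies are increments of forms attached to the arrows between times.

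By \eqref{eq:c} and \eqref{eq:totals},
\[
\mathcal E(e,k)=\frac{c_kc_{k+1}-c_{k-1}c_k}{D}\,\phi^2+\varepsilon(e,k),\qquad
\varepsilon(e,k)=\sum_vP_v(e,k)\,\beta_v(e_k)^2.
\]
Fix $\kappa>\max_e|\rho(y_e)|^2$, and put
\[
Q=T^{-4}(\kappa\phi^2-|\rho|^2),\qquad Q_{e,k}=Q+\sum_{1\le j\le k}\varepsilon(e,j).
\]

\begin{lemma}\label{lem:partial}
For $0\le k\le10$ we have $\|Q_{e,k}\|_{e_k,e_{k+1}}=O(D/T)$. Moreover,
\begin{equation}\label{eq:row}
Q_{e,11}(\oo,s)=O(T^{-3}a_{11}|\hat g_es|).
\end{equation}
\end{lemma}

\begin{proof}
For $k=0$ the norm is $O(T^{-4})/(c_{-1}T^{-3})=O(D/T)$.

Let $1\le k\le10$. Then $Q_{e,k}$ is a sum of boundedly many terms $\pm\gamma^2$, each satisfying
\begin{equation}\label{eq:types}
\|\gamma\|_{e_k}\text{ is moderate}\qquad\text{or}\qquad\|\gamma\|_{e_{k+1}}=O(1).
\end{equation}
Indeed, the terms from $Q$, the resets, the ballast and the spare pairs have $\gamma=O(1)$. A main bump contributes at step $j$ a covector of norm $O(1)$ at $e_{j-1}$ or $e_{j+1}$. So (N2) gives \eqref{eq:types}. In both cases of \eqref{eq:types}, (N1) and (N2) give $\|\gamma\|_{e_k}\|\gamma\|_{e_{k+1}}=O(DT^{-3})$.

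The terms of $\varepsilon(e,11)$ have norm $O(1)$ at $e_{10}$ or at $e_{11}$. So all terms of $Q_{e,11}$ satisfy \eqref{eq:types} with $k=10$. In the first case, $\gamma(\oo)\gamma(s)$ is at most a moderate multiple of $a_{10}|\hat g_es|$, and $a_{10}/a_{11}=O(T^{10}/D)$. In the second case, $\gamma(\oo)=O(a_{11})$ and $\gamma(s)=O(T^{-3}|\hat g_es|)$. This proves \eqref{eq:row}.
\end{proof}

\begin{lemma}\label{lem:balance}
Let the spare deviations be zero. The covectors $u_e=O(T^{-2})$ can be chosen so that, for every edge,
\[
R_e:=Q\circ\hat g_e-Q_{e,12}=\phi^2+T^{-4}|\rho|^2+O(T^{-6}).
\]
\end{lemma}

\begin{proof}
Let $R'$ be the value of $R_e-\phi^2$ when all the balancing deviations are zero. The terms $\gamma^2$ of $\varepsilon(e,12)$ then come from main bumps and have $\gamma(s)=O(T^{-3}|\hat g_es|)$. With \eqref{eq:row} this gives
\[
R'(\oo,s)=\lambda Q(y_e,\hat g_es)+O(\lambda T^{-6}|\hat g_es|).
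\]
In particular $R'(\oo,\oo)$ is positive and $\asymp\lambda^2T^{-4}$. Define $u_e$ by
\[
u_e(\hat g_es)=\frac{R'(\oo,s)}{\sqrt{2R'(\oo,\oo)}}.
\]
Then $u_e=O(T^{-2})$, and $\oo$ lies in the kernel of $R''=R'-2(u_e\circ\hat g_e)^2$.

On $\ker\phi$, every term $\gamma^2$ of the sums $\varepsilon(e,k)$ in $R'$ has $\gamma=O(T^{-3})$. Since $h_e=O(T^{-1})$, the forms $Q\circ\hat g_e$ and $(u_e\circ\hat g_e)^2$ are also $O(T^{-6})$ there. Hence $R''=T^{-4}|\rho|^2+O(T^{-6})$.

The balancing deviations add $2(u_e\circ\hat g_e)^2$ to $\varepsilon(e,12)$, and $O(T^{-10})$ at the resets. So $R_e=\phi^2+R''+O(T^{-10})$.
\end{proof}

\subsection{Rounding}\label{sec:round}

We now return to the matrices $g_e$, and move all the data into $\OO$.

Put $Z'=Z\,\Pi!\,T^6$. Every real number $r$ is within $O(\lambda^{-10})$ of a tame element of $Z'\OO$, which we call a \emph{rounding} of $r$. To see this, regard $\OO$ as a lattice in $\R^d$, with the identity embedding first. Choose $\alpha\in\OO$ at bounded distance from $(r\lambda^{11}/Z',0,\ldots,0)$, and take $Z'\lambda^{-11}\alpha$.

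For each mean profile, balancing deviation and ballast profile, round the circumferences and the heights at the vertices of $\GG$. Then restore each closing equation, now taken with $g_e$, by changing one circumference. For a pair use the reset position, which requires division by $T^6$. For the ballast use position $10$ or $11$, which requires division by an integer at most $\Pi$. Round the covectors of the main bumps, and form the profiles of $v^\pm$ as before, using $(2\bar w\pm f)/(2\pm1)$ at exceptional steps. All circumferences now have entries in $Z\OO$.

Next consider the unit pairs of $(\tau,S)$, and fix the coordinates of one time in $S$. For each $i\le n$, add the bump of the covector $\lambda^{-5}s_i$ to the band $v^+$ in $Z$ of these pairs. Leave $v^-$ unchanged. We make identical choices for these $Z$ pairs, so every energy has entries in $Z\OO$.

The new profiles are tame and satisfy \eqref{eq:profile} exactly. Each covector has changed by $O(\lambda^{-4})$, and each energy by $O(\lambda^{-3})$. At every time $|s|_t$ is at least a constant times $|s|/D$, while $\lambda>D^{12}$. So these changes do not affect the estimates of Lemma~\ref{lem:errors}.

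Let $\QQ$ be a symmetric rounding of $c_0c_1\phi^2/D+Q$, plus $\eta$ times the identity matrix. Here $\eta\in Z'\OO$ is chosen, by the same lattice argument, so that
\[
\eta=O(\lambda^{-10}),\qquad\sigma(\eta)\sim\pm T^{C'}\quad(\sigma\ne\mathrm{id}).
\]
We take the plus sign if the $\sigma(g_e)$ expand, and the minus sign if they contract. Consider
\[
\tilde R_e=\QQ\circ g_e-\QQ-\sum_{k=1}^{12}\mathcal E(e,k).
\]
This form equals $R_e+O(\lambda^{-3})$, so it is positive definite by Lemma~\ref{lem:balance}. At each other embedding, (b) shows that $\eta(g_e^\tr g_e-1)$ has all its eigenvalues at least $T^{C'}/2$. The remaining terms are tame. For a large absolute $C'$, therefore, $\tilde R_e$ is tame and totally positive definite.

Its entries lie in $Z\OO$, so Lemma~\ref{lem:squares} gives $\tilde R_e=4\sum_{i=1}^{2n+3}f_i^2$. The $f_i$ are necessarily tame and $O(1)$. Use them as the covectors of the spare pairs of $e$. This adds exactly $\tilde R_e$ to the total energy of $e$, and changes nothing in the other edges. We have obtained
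\begin{equation}\label{eq:energy}
\QQ\circ g_e-\QQ=\sum_{k=1}^{12}\mathcal E(e,k)\qquad\text{for every edge }e.
\end{equation}

\subsection{Interpolation}

For times of opposite parity put $\Gamma^0(t,\tau)=c(t)\otimes c(\tau)/D$. We define tame bilinear forms $\Gamma(t,\tau)$ over $\OO$, with $\Gamma(\tau,t)$ the transpose of $\Gamma(t,\tau)$. For non-neighbours take a rounding of $\Gamma^0$. For neighbours take
\[
\Gamma(e_k,e_{k+1})=\QQ+\sum_{1\le j\le k}\mathcal E(e,j),\qquad0\le k\le12.
\]
By \eqref{eq:energy}, this is consistent on the shared arrows $p_0\to p_1$. We claim that
\begin{equation}\label{eq:gamma}
\|\Gamma(t,\tau)-\Gamma^0(t,\tau)\|_{t,\tau}=O(D/T).
\end{equation}

On the arrow $e_k\to e_{k+1}$ the difference is $Q_{e,k}+O(\lambda^{-3})$. Here $Q_{e,k}$ is formed from the unrounded profiles, with the spare covectors just chosen. Lemma~\ref{lem:partial} covers $k\le10$, and also $k=11$ when the first argument is $\oo$. Finally, \eqref{eq:energy} gives
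\[
Q_{e,11}=Q\circ\hat g_e-\varepsilon(e,12)+O(\lambda^{-3}),
\]
so $Q_{e,11}(s,s')=O(T^{-4}|\hat g_es||\hat g_es'|)$. For $s\in\ker\phi$ this is $O(D/T)\,|s|_{e_{11}}|s'|_{e_{12}}$. This proves \eqref{eq:gamma}.

For $(\tau,S)$ and $t\in S$, let $F$ be the matrix whose rows are the differences $z_{v^+}(t)-z_{v^-}(t)$ over the main and unit pairs of $(\tau,S)$. It does not depend on $t\in S$, and the same differences vanish for $t\notin S$.

\begin{lemma}\label{lem:inverse}
$F$ has a tame left inverse $F^+$ over $\OO$ such that $xF^+=O(\|x\|_S)$ for every covector $x$.
\end{lemma}

\begin{proof}
By \eqref{eq:basis}, the main rows give a real left inverse with this bound. Let $F_1$ be a rounding of it. Since $F=O(\lambda)$, we have $1-F_1F=O(\lambda^{-9})$. The unit rows give a tame left inverse $F_0=O(\lambda^5)$ over $\OO$. Then
\[
F^+=F_1+(1-F_1F)F_0
\]
is a tame left inverse. It differs from the real one by $O(\lambda^{-4})$, and $|x|=O(\lambda\|x\|_S)$.
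\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Fix $\tau$ and one of its blocks $S$. For $t\in S$ put
\[
G=\Gamma(t,\tau)-\sum_vz_v(t)\otimes w_v(\tau).
\]
This does not depend on $t\in S$. Indeed, across a step centred at $\tau$, both terms increase by the energy of that step. By \eqref{eq:totals}, Lemma~\ref{lem:errors} and \eqref{eq:gamma}, we have $\|G\|_{t,\tau}=O(D/T)$ for every $t\in S$.

By Lemma~\ref{lem:inverse} we can write $G=\sum_lF_{(l)}\otimes\gamma_l$, where the $F_{(l)}$ are the rows of $F$ and the $\gamma_l$ are tame covectors with $\|\gamma_l\|_\tau=O(D/T)$. In the $l$th pair, add $\pm\gamma_l$ to $w_{v^\pm}(\tau)$. These bands have multiplicity zero at all steps centred at $\tau$, so \eqref{eq:profile} is preserved. The sums for $t\notin S$ do not change. Doing this for all $(\tau,S)$ gives
\begin{equation}\label{eq:gram}
\sum_vz_v(t)\otimes w_v(\tau)=\Gamma(t,\tau)\qquad\text{for all $t,\tau$ of opposite parity.}
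\end{equation}

Let $X$ and $B$ be the matrices listing all the heights and all the circumferences of the even bands, with one matrix row for each band. Let $Y$ and $B'$ be the corresponding matrices for the odd bands. By \eqref{eq:gram}, $X^\tr B=B'^\tr Y$. Each time occurs as a singleton block. Taking differences within pairs and applying Lemma~\ref{lem:inverse}, we obtain tame left inverses $X^+$ and $Y^+$.

Let $\Omega_0$ have all its entries equal to one rounding of $D$. Put $L=B-\Omega_0Y$ and $L'=B'-\Omega_0^\tr X$, so that $X^\tr L=L'^\tr Y$. Define
\[
\Omega=\Omega_0+LY^++(L'X^+)^\tr-(X^+)^\tr(L'^\tr Y)Y^+.
\]
Direct multiplication gives $\Omega Y=B$ and $\Omega^\tr X=B'$. This is \eqref{eq:aim}.

By \eqref{eq:totals}, up to rounding errors, the covectors in $L$ and $L'$ are the $w_v(\tau)-c(\tau)$, and the blocks of $L'^\tr Y$ are the forms $\Gamma-\Gamma^0$. All of these have norm $O(D/T)$. By Lemma~\ref{lem:inverse}, every entry of $\Omega$ is therefore $D+O(D/T)$. Every entry is also tame. Since $H$ is large, \eqref{eq:dom} applies to all the entries.

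Let $X_p$ list the heights at $p_0$ and $p_1$. It is injective, by Lemma~\ref{lem:inverse}. Let $W_e$ perform the steps $(e,1),\ldots,(e,12)$ in order, twisting $v$ exactly $P_v(e,k)$ times at step $k$. Then $W_eX_p=X_{p'}g_e$.

For $s\in\mathcal B$, our bounds give $X_ps=O(1)$ and $w_v(e_k)(s)=c_k(\phi(s)+o(1))$ for $1\le k\le12$. Every band is twisted at some step $k\ge2$, and $c_k\to\infty$ for such $k$. Hence $W_e$ is full and $X_{p'}g_es>0$.

Finally, replace each band by $d$ bands, each entry $\alpha$ of $\Omega$ by the block $\alpha(E)$, and $X_p$ by $X_p\otimes\mathbf w$. Replace each twist by the $d$ corresponding twists. The blocks are symmetric and $\alpha(E)\mathbf w=\alpha\mathbf w$, so all the conclusions persist. The new matrix has positive integer entries.
\end{proof}

\section{Substitution rules}\label{sec:subst}

\subsection{Vectors that store two counters}

Let $H$ be as in Theorem~\ref{thm:real}, and put $N=12H+2$. Let $\ell\equiv3\pmod4$, so that $d-1$ is even. By Dirichlet's unit theorem, for each $T$ there are positive units $r$ and $\lambda$ with
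\[
r\asymp T^{-1},\quad|\sigma(r)|\asymp T^{\frac1{d-1}},\qquad
\lambda\asymp T^{12H},\quad|\sigma(\lambda)|\asymp T^{\pm\frac12-\frac{12H}{d-1}}.
\]
Each sign is used for half of the embeddings $\sigma\ne\mathrm{id}$. Put $q=r^N$, so that $\lambda q\asymp T^{-2}$. For $b\in\{-1,0,1\}$ define elements of $GL_3(\OO)$ by
\begin{align*}
A&=\operatorname{diag}(1,q,q),&\Delta_b&=\operatorname{diag}(1,q,qr^{-b}),\\
\Theta s&=(s_1,\ s_1-s_3,\ s_2),&\Lambda_bs&=(s_1+(q^{-b}-1)q^Ns_3,\ s_2,\ s_3).
\end{align*}
Consider the product of $N$ factors
\begin{equation}\label{eq:factor}
G_b=(\Theta\Delta_b)\,\Delta_b^{N-2}\,(\Delta_b\Lambda_b).
\end{equation}
It acts by
\[
G_bs=\big(s_1+(q^{-b}-1)q^Ns_3,\ \ s_1-q^Ns_3,\ \ q^Ns_2\big).
\]
For integers $m,n\ge0$ put
\[
s(m,n)=(1+q^{m+n+2N},\ q^m,\ q^{m+n+N}).
\]
These vectors lie on distinct rays. If $m+b\ge0$, then $G_b\,s(n,m+b)=(1+q^{m+n+2N},1,q^{n+N})$. Hence
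\begin{equation}\label{eq:key}
s(m,n)=A^m\,G_b\,s(n,m+b).
\end{equation}
Thus the expansion of $s(m,n)$ displays the first counter as a run of $m$ letters $A$. The vector that remains still records both counters.

\subsection{Proofs of Theorems \ref{thm:exist} and \ref{thm:undec}}

A \emph{machine} has finitely many states $i$, and acts on configurations by
\[
(i,m,n)\mapsto(i',n,m+b).
\]
Here $i'$ and $b\in\{-1,0,1\}$ depend only on $i$ and on whether $m=0$, and $b\ge0$ if $m=0$. By inserting moves with $b=0$, such machines simulate ordinary two-counter machines.

By Minsky's theorem \cite{Mi}, there is a two-counter machine that, started on $(2^a,0)$, halts exactly when $a\in\mathcal A$. It simulates a machine with several counters by storing them as exponents of distinct primes. We let one of those counters count the steps, and we replace halting by a loop with $b=0$. The run is then eventually periodic if $a\in\mathcal A$, and has unbounded counters otherwise.

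\begin{proof}[Proof of Theorem~\ref{thm:undec}]
For each state $i$, give $\GG$ two vertices $i^0$ and $i^+$, and edges $i^+\to i^0$ and $i^+\to i^+$ labelled $A$. If $(i',b)$ is the instruction at $i$ for $m=0$, add a path of $N$ edges from $(i')^0$ to $i^0$. Label its edges by the factors in \eqref{eq:factor}, read from right to left. For the instruction with $m>0$, add the analogous path ending at $i^+$. Let $g_e$ be $\lambda$ times the label of $e$.

We check the hypotheses of Theorem~\ref{thm:real} in dimension three. The labels $\Theta\Delta_b$ have $y_e=(1,1,0)$, and all other labels have $y_e=(1,0,0)$. Each of $i^0$ and $i^+$ has one incoming edge of each kind, and every other vertex has a single incoming edge. The singular values of $h_e$ are among $\lambda q\asymp T^{-2}$ and $\lambda qr^{-b}\asymp T^{b-2}$. The only perturbation comes from $\Lambda_b$, and it has size $O(\lambda q^{N-1})=O(\lambda^{-10})$. This gives (a).

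The labels and their inverses have entries that are fixed Laurent polynomials in $r$. If $d$ is large in terms of $H$, their images under $\sigma\neq\mathrm{id}$ are $O(T^{1/8})$, and $12H/(d-1)\le1/8$. This gives (b).

Take $\mathcal B=[1,2]\times[0,1]^2$. Fix one large $T$, and fix the Penner system given by the theorem.

Start the machine at a configuration $(i,m,n)$, and apply \eqref{eq:key} at each move. We obtain an infinite backward path of edges $e^{(k)}:p^{(k)}\to p^{(k-1)}$ with $p^{(0)}=i^0$, and vectors $s^{(k)}$ with
\[
s^{(0)}=s(m,n),\qquad s^{(k-1)}=\lambda^{-1}g_{e^{(k)}}s^{(k)}.
\]
The explicit formulas show that every $s^{(k)}$ lies in $\mathcal B$. The vectors $x^{(k)}=\lambda^{-k}X_{p^{(k)}}s^{(k)}$ are therefore positive, and they satisfy $x^{(k-1)}=W_{e^{(k)}}x^{(k)}$. By Lemma~\ref{lem:iet}(i), $f_{x^{(0)}}$ is minimal and linearly recurrent.

If the run is eventually periodic, so is the path, and $f_{x^{(0)}}$ is substitutive by Lemma~\ref{lem:iet}(ii). If the counters are unbounded, the $s^{(k)}$ lie on infinitely many rays. So do the $x^{(k)}$, because the finitely many maps $X_p$ are injective. Then $f_{x^{(0)}}$ is not substitutive, by Lemma~\ref{lem:iet}(iii).

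For the input $a$ we have $x^{(0)}=X_{i^0}\,s(2^a,0)$, where $i$ is the initial state. Since $X_{i^0}$ and $q$ are fixed, this vector over $K$ is computable from $a$.
\end{proof}

Theorem~\ref{thm:exist} follows by taking $\mathcal A$ empty. For Example~\ref{ex}, always use $b=1$ and start from $s(0,0)$. No zero test is needed, so $\GG$ can consist of one loop labelled $A$ and one cycle for $G_1$ through the same vertex. Their words are $W$ and $V$, and the first counter takes the values $0,0,1,1,2,2,\ldots$.

\section{Translation surfaces}

Let $x=x^{(0)}$ be one of the vectors constructed above for a run with unbounded counters. Replace each cell in row $i$ and column $j$ by a rectangle of height $x_i$ and width $x_j$. Glue the right side of $a$ to the left side of $a^\to$, and the top of $a$ to the bottom of $a^\uparrow$. This gives a connected translation surface. The map $f_x$ describes how lines of slope one pass from each rectangle to the next.

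\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Use as coordinates the difference and the sum of the horizontal and vertical coordinates. The sides of a cell are then $(x_j,l_j)$ and $(-x_i,l_i)$, with $l=x$ initially.

Each row is a cylinder. Cut row $i$ again, along segments that wind once more around it. This replaces $(-x_i,l_i)$ by $(-x_i+(\Omega x)_i,\ l_i+(\Omega l)_i)$ and preserves the gluing pattern. Columns behave in the same way. Undoing $k$ full words therefore decomposes the same surface into parallelograms with sides $(x_j^{(k)},l_j^{(k)})$ and $(-x_i^{(k)},l_i^{(k)})$.

The vector $l^{(k)}$ is obtained from $l$ by applying $k$ full words from a finite set, so its coordinates are comparable. The area is constant, so they are $\asymp1/\delta_k$, with $\delta_k$ as in Lemma~\ref{lem:iet}. After applying $\operatorname{diag}(\delta_k^{-1},\delta_k)$, the parallelograms lie in a compact nondegenerate family. Since $\delta_{k+1}\asymp\delta_k\to0$, the forward geodesic stays in a compact set.

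Suppose that a pseudo-Anosov map of the marked surface preserves the foliation. It is affine for a second translation structure with the same first coordinate. A side at level $k$ has variation $O(\delta_k)$ in this coordinate. It is homotopic to a concatenation of $O(1/\delta_k)$ original sides, whose variation in the new second coordinate is $O(1/\delta_k)$. Its geodesic representative in the second structure minimizes both variations.

Hence one power of the pseudo-Anosov map carries all these representatives to paths of bounded length between marked points. Such paths have only finitely many holonomy vectors. The $x^{(k)}$ would then lie on finitely many rays, which is false.
\end{proof}

\begin{thebibliography}{HKW}
\bibitem[Ad]{Ad} B. Adamczewski, \emph{Codages de rotations et ph\'enom\`enes d'autosimilarit\'e}, J. Th\'eor. Nombres Bordeaux \textbf{14} (2002).
\bibitem[BMP]{BMP} P. Bal\'a\v{z}i, Z. Mas\'akov\'a and E. Pelantov\'a, \emph{Characterization of substitution invariant words coding exchange of three intervals}, Integers \textbf{8} (2008).
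\bibitem[BC]{BC} M. D. Boshernitzan and C. R. Carroll, \emph{An extension of Lagrange's theorem to interval exchange transformations over quadratic fields}, J. Anal. Math. \textbf{72} (1997).
\bibitem[BG]{BG} W. Bosma and D. Gruenewald, \emph{Complex numbers with bounded partial quotients}, J. Aust. Math. Soc. \textbf{93} (2012).
\bibitem[DU]{DU} V. Delecroix and C. Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, Geom. Dedicata \textbf{176} (2015).
\bibitem[DP]{DP} F. Dolce and D. Perrin, \emph{Interval exchanges, admissibility and branching Rauzy induction}, arXiv:1305.0120.
\bibitem[Dur]{Du} F. Durand, \emph{A characterization of substitutive sequences using return words}, Discrete Math. \textbf{179} (1998).
\bibitem[FZ]{FZ} S. Ferenczi and L. Q. Zamboni, \emph{Structure of $k$-interval exchange transformations: induction, trajectories, and distance theorems}, J. Anal. Math. \textbf{112} (2010).
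\bibitem[HKW]{HKW} E. Harriss, H. Koivusalo and J. J. Walton, \emph{When is a cut and project set substitutional?}, arXiv:2512.13659.
\bibitem[HL]{HL} E. O. Harriss and J. S. W. Lamb, \emph{One-dimensional substitution tilings with an interval projection structure}, arXiv:math/0601187.
\bibitem[He]{He} D. Hensley, \emph{Continued Fractions}, World Scientific, 2006.
\bibitem[HKK]{HKK} J. S. Hsia, Y. Kitaoka and M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. \textbf{301} (1978).
\bibitem[KM]{KM} D. H. Kim and S. Marmi, \emph{Bounded type interval exchange maps}, arXiv:1307.3511.
\bibitem[KCG]{KCG} P. Koiran, M. Cosnard and M. Garzon, \emph{Computability with low-dimensional dynamical systems}, Theoret. Comput. Sci. \textbf{132} (1994).
\bibitem[Mi]{Mi} M. L. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.
\bibitem[Pa]{Pa} J. Pankau, \emph{Salem number stretch factors and totally real fields arising from Thurston's construction}, Geom. Topol. \textbf{24} (2020).
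\bibitem[Pe]{Pe} R. C. Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. \textbf{310} (1988).
\bibitem[PLV]{PLV} G. Poggiaspalla, J. H. Lowenstein and F. Vivaldi, \emph{Geometric representation of interval exchange maps over algebraic number fields}, arXiv:0705.1073.
\bibitem[SS]{SS} H. Shin and B. Strenner, \emph{Pseudo-Anosov mapping classes not arising from Penner's construction}, Geom. Topol. \textbf{19} (2015).
\bibitem[Th]{Th} W. P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988).
\end{thebibliography}
\end{document}
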